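# A short proof of Haiman's vanishing theorem by reciprocity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be the tautological bundle and $P$ the Procesi bundle on the Hilbert scheme of $n$ points in the plane. Haiman proved that $P\otimes B^{\otimes l}$ has no higher cohomology and that its sections form the polygraph ring $R(n,l)$. We give a short proof using only standard algebraic geometry. The new ingredient is a reciprocity law that exchanges $n$ and $l$ and reduces the theorem to a bound on fibre dimensions. We assume neither the $n!$ theorem nor the polygraph freeness theorem. The geometric form of the former is proved along the way, and the latter is a corollary.

## 1. Introduction

### 1.1. The theorem

We work over $\mathbb C$. Put $A=\mathbb C[a,b]$ and $V=\operatorname{Spec}A$. Let $H_n$ be the Hilbert scheme of ideals of colength $n$ in $A$, and let $\sigma:H_n\to V^n/S_n$ be the Hilbert–Chow morphism. On $H_n$ there is a tautological sequence
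$$0\longrightarrow M\longrightarrow A\otimes\mathcal O\longrightarrow B\longrightarrow 0,\tag{1}$$
whose fibre at $I$ is $0\to I\to A\to A/I\to0$. Put $\mathcal O(1)=\det B$.

The *isospectral Hilbert scheme* is the reduced fibre product
$$X_n=(H_n\times_{V^n/S_n}V^n)_{\rm red}.$$
Let $\rho:X_n\to H_n$ be the finite projection, and put $P=\rho_*\mathcal O_{X_n}$. The *polygraph* is the reduced subscheme
$$Z(n,l)=\{(p_1,\dots,p_n,q_1,\dots,q_l)\in V^n\times V^l:\ q_k\in\{p_1,\dots,p_n\}\text{ for all }k\}.$$
Its coordinate ring is denoted $R(n,l)$.

**Theorem A (Haiman).** *Let $n\ge1$ and $l\ge0$.*

1. *$X_n$ is Gorenstein with canonical sheaf $\rho^*\mathcal O(-1)$, and $P$ is locally free of rank $n!$.*
2. *$H^i(H_n,P\otimes B^{\otimes l})=0$ for $i>0$. The natural map $\mathbb C[V^n]\otimes A^{\otimes l}\to H^0(H_n,P\otimes B^{\otimes l})$ induces an isomorphism*
$$R(n,l)\xrightarrow{\ \sim\ }H^0(H_n,P\otimes B^{\otimes l}).$$

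Part 2 is the main theorem of [H2] (Theorem 2.1 there). Part 1 is the geometric form of the $n!$ theorem [H1], which [H2] takes as an input.

### 1.2. Previous work

Haiman's proof of part 2 has five ingredients:

- the freeness of $R(n,l)$ over a polynomial subring, proved by a long basis construction in [H1, §4];
- part 1, which he deduces from that freeness;
- the derived McKay correspondence of Bridgeland, King and Reid [BKR];
- the new intersection theorem of Peskine–Szpiro and Roberts;
- an explicit calculation on curvilinear charts.

There are other approaches to part 1. Bezrukavnikov and Kaledin [BK] constructed a Procesi bundle by quantization in positive characteristic. Ginzburg [Gi] used Hodge modules to show that the normalization of $X_n$ is Gorenstein. Losev [L] reproved this and showed that the normalization map is bijective. Recently Griffeth [Gr] gave a short proof of the $n!$ theorem using Cherednik algebras and the Kempf–Ness theorem. These results do not give part 2.

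Some cases of part 2 have independent proofs: Danila [D] for the summand $B$, Kumar and Thomsen [KT] for the vanishing for $\mathcal O(k)$ with $k>0$, and Scala for $l=1$ (see [S, §1.6]). For general $l$, I know of no proof other than Haiman's.

### 1.3. What is new

We prove both parts of Theorem A in a single induction (§§2–5), assuming none of the five ingredients above. The key statement appears to be new.

**Theorem B (reciprocity).** *For $n,l\ge1$ and all $i$, there is an isomorphism of $\mathbb C[V^n\times V^l]$-modules*
$$H^i(X_n,M^{\otimes l})\cong H^i(X_l,M^{\otimes n}).$$

On each side, $M$ is pulled back from the corresponding Hilbert scheme, and tensor products are over the structure sheaf.

The fibres of $X_l\to V^l$ have dimension at most $l-1$, so the right side vanishes for $i\ge l$. By (1), this bound gives both the vanishing and the description of sections in Theorem A. Reciprocity itself follows from a depth count. We prove it for slightly more general spaces than $X_n$, so that it can be applied before $X_n$ is known to be Cohen–Macaulay.

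Several ideas are borrowed:

- The induction through the nested Hilbert scheme, and the use of duality to descend the Gorenstein property, are from [H1].
- The description of the nested scheme as a projectivization, and the count of generators against socle elements, follow Ellingsrud and Strømme [ES].
- Formula (5) is a coherent version of Deligne's construction of the intersection complex; compare [AB].
- Proving surjectivity through a kernel sheaf such as $M$ is the standard method of Green and Lazarsfeld.
- Theorem B was suggested by Macdonald–Koornwinder duality and the related plethystic identities of [GHT]. These play no role in the proof.

In §6 we deduce the polygraph freeness theorem and Haiman's companion theorem on the zero fibre.

### 1.4. Standard facts used

We use Koszul complexes, Serre vanishing, the projection formula, adjunction and Grothendieck duality [Ha1], together with the following.

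**(F1)** The morphism $\sigma$ is projective and is an isomorphism over the locus of $n$ distinct points. The line bundle $\mathcal O(1)$ is ample, by Grothendieck's embedding of $H_n$ in a Grassmannian. The scheme $H_n$ is smooth and irreducible of dimension $2n$ [F].

**(F2)** If $h$ is proper and $\mathcal E$ is coherent, then $R^ih_*\mathcal E$ vanishes near $z$ for $i>\dim h^{-1}(z)$ [EGA, 4.2.2].

**(F3)** Let $\mathcal E$ be a coherent sheaf on a variety, let $Z$ be a closed subset, and let $j$ be the inclusion of its complement. Suppose that $\operatorname{depth}\mathcal E_w\ge s$ at every scheme point $w\in Z$. Then $\mathcal H^i_Z(\mathcal E)=0$ for $i<s$ [Ha2, §3]. Equivalently, the cone of $\mathcal E\to Rj_*j^*\mathcal E$ has cohomology only in degrees $\ge s-1$.

## 2. Models

Since $B$ is locally free, (1) splits locally. So $M$ is locally a direct summand of a free sheaf of infinite rank. In particular $M$ is flat, and the projection formula applies to it. The sequence (1) stays exact after any pullback or tensor product. We keep the names $M$, $B$ and $\mathcal O(1)$ for pullbacks.

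For a scheme $Y$ over $H_n$, the sheaf $M$ is an ideal in $A\otimes\mathcal O_Y$. It is therefore the direct image of an ideal sheaf $\mathcal I$ on $Y\times V$, the universal ideal.

**Lemma 1.** *On $Y\times V$ there is an exact sequence $0\to B\to K\to\mathcal I\to0$, where $K$ is locally free of rank $n+1$ and $\det K\cong\det B$.*

*Proof.* Let $\alpha,\beta$ be the endomorphisms of the $\mathcal O_Y$-module $B$ given by multiplication by $a,b$. The pullback of $B$ to $Y\times V$ corresponds to the module $B[a,b]$. The Koszul complex of $a-\alpha$ and $b-\beta$ on this module gives an exact sequence on $Y\times V$:
$$0\to B\to B^{\oplus2}\xrightarrow{\ \partial\ }B\to\mathcal O/\mathcal I\to0 .$$
The unit section $\mathcal O\to B$ lifts the surjection $\mathcal O\to\mathcal O/\mathcal I$. Hence $(\partial,1):B^{\oplus2}\oplus\mathcal O\to B$ is surjective. Let $K$ be its kernel, which has the stated rank and determinant. The projection $K\to\mathcal O$ has image $\mathcal I$ and kernel $\ker\partial\cong B$. ∎

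For a tuple $z$ of points of $V$, write $|z|$ for the number of distinct entries.

**Definition.** An *$n$-model* is an integral Cohen–Macaulay variety $Y$ with a proper morphism $Y\to X_n$, such that the composite $f:Y\to V^n$ is birational and:

- **(M1)** $\dim f^{-1}(p)\le n-|p|$ for all $p\in V^n$;
- **(M2)** $H^i(Y,\mathcal O)=H^i(Y,M)=0$ for $i>0$.

The map $f$ is proper and birational, and $V^n$ is normal. So $H^0(Y,\mathcal O)=\mathbb C[V^n]$, and (1) gives maps
$$\operatorname{ev}_l:\ \mathbb C[V^n\times V^l]=\mathbb C[V^n]\otimes A^{\otimes l}\longrightarrow H^0(Y,B^{\otimes l}).$$

**Lemma 2.** *For an $n$-model $Y$, the kernel of $\operatorname{ev}_l$ is the ideal of $Z(n,l)$. In particular, $H^0(Y,M)$ is the ideal of $Z(n,1)$.*

*Proof.* Since $Y$ is integral, a section of $B^{\otimes l}$ is zero if and only if it vanishes at every point of the dense open set where $|p|=n$. At such a point, the fibre of $B^{\otimes l}$ is the ring of functions on $\{p_1,\dots,p_n\}^l$. So a polynomial lies in the kernel if and only if it vanishes on the part of $Z(n,l)$ where $|p|=n$. That part is dense in $Z(n,l)$. ∎

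## 3. Reciprocity

Let $Y$ be an $n$-model and let $l\ge1$. Put
$$W=V^n\times V^l,\qquad h=f\times\mathrm{id}:Y\times V^l\to W .$$
Let $\mathcal I_k$ be the pullback of $\mathcal I$ along the $k$-th projection $Y\times V^l\to Y\times V$. Set
$$\mathcal E=\mathcal I_1\otimes\cdots\otimes\mathcal I_l,\qquad C=Rh_*\mathcal E .$$
The direct image of $\mathcal E$ on $Y$ is $M^{\otimes l}$. Since $W$ is affine,
$$H^i(Y,M^{\otimes l})=\Gamma(W,\mathcal H^i(C)).\tag{2}$$
The fibres of $h$ have dimension at most $n-1$, so (F2) gives
$$H^i(Y,M^{\otimes l})=0\qquad\text{for } i\ge n.\tag{3}$$

**Proposition 3.** *If $Y$ is an $n$-model and $Y'$ is an $l$-model, then $H^i(Y,M^{\otimes l})\cong H^i(Y',M^{\otimes n})$ as $\mathbb C[W]$-modules, for all $i$.*

*Proof.* We describe $C$ in a way that is symmetric in the two factors of $W$. For $z=(p,q)\in W$ put
$$c=n+l-|z|,\qquad d=n-|p|,\qquad t=\#\{k: q_k\in\{p_1,\dots,p_n\}\}.$$
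Since $|z|\le|p|+(l-t)$, we have
$$d+t\le c.\tag{4}$$
Let $U_s\subseteq W$ be the open set where $c\le s$. Then $U_{n+l-1}=W$. Let $\mathcal J$ be the ideal sheaf of the reduced union $\bigcup_{i,k}\{p_i=q_k\}$ in $W$. We claim that
$$C|_{U_1}\cong\mathcal J|_{U_1},\qquad C|_{U_s}\cong\tau_{\le s-2}\,Rj_*\bigl(C|_{U_{s-1}}\bigr)\quad\text{for }s\ge2.\tag{5}$$
Here $j:U_{s-1}\hookrightarrow U_s$ is the inclusion, and $\tau$ is the usual truncation of complexes.

*Step 1: the local form of $\mathcal E$.* If $q_k\notin\{p_1,\dots,p_n\}$, then $\mathcal I_k=\mathcal O$ over a neighbourhood of $z$. So over a neighbourhood of $z$, the sheaf $\mathcal E$ is a tensor product of only $t$ of the $\mathcal I_k$.

Tensor together the $t$ corresponding resolutions from Lemma 1. After direct image to $Y$, this is a tensor product over $\mathcal O_Y$ of flat resolutions of flat modules, so it is again a resolution. Thus, over a neighbourhood of $z$, the sheaf $\mathcal E$ has a locally free resolution of length $t$.

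*Step 2: points with $t\le1$.* Near such a point, $C$ agrees with $Rh_*\mathcal O$ or with some $Rh_*\mathcal I_k$. These complexes correspond to
$$R\Gamma(Y,\mathcal O)\otimes A^{\otimes l}\qquad\text{and}\qquad R\Gamma(Y,M)\otimes A^{\otimes(l-1)}.$$
By (M2) and Lemma 2, the natural map $C\to Rh_*\mathcal O=\mathcal O_W$ therefore identifies $C$ with $\mathcal J$ on the open set where $t\le1$. This set contains $U_1$ by (4), which proves the first half of (5).

*Step 3: for $s\ge2$, the complex $C|_{U_s}$ has cohomology only in degrees $\le s-2$.* Let $z\in U_s$. If $t\le1$, then $C$ is concentrated in degree $0$ near $z$, by Step 2. If $t\ge2$, then (M1) and (4) give
$$\dim h^{-1}(z)\le d\le s-2,$$
and (F2) applies.

*Step 4: for $s\ge2$, the map $C|_{U_s}\to Rj_*(C|_{U_{s-1}})$ is an isomorphism on $\mathcal H^i$ for $i\le s-2$.* Divide $U_s\setminus U_{s-1}$ into finitely many locally closed pieces, according to which entries of $z$ coincide. Each piece $\Sigma$ has codimension $2s$ in $W$, and $d$ and $t$ are constant on it.

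By (M1), the set $h^{-1}(\Sigma)$ has codimension at least $2s-d$ in the Cohen–Macaulay variety $Y\times V^l$. At every scheme point $w$ of $h^{-1}(\Sigma)$, Step 1 and (4) give
$$\operatorname{depth}\mathcal E_w\ \ge\ \dim\mathcal O_w-t\ \ge\ 2s-d-t\ \ge\ s .$$
Apply (F3) to the open immersion $h^{-1}(U_{s-1})\hookrightarrow h^{-1}(U_s)$. Then apply $Rh_*$, which preserves lower bounds on cohomological degree. It follows that the cone of $C|_{U_s}\to Rj_*(C|_{U_{s-1}})$ has cohomology only in degrees $\ge s-1$. This proves Step 4.

Steps 3 and 4 together give the second half of (5).

Now let $C'$ be the complex on $W$ built in the same way from $Y'$, with the roles of $p$ and $q$ exchanged. This exchange changes neither the sets $U_s$ nor the ideal $\mathcal J$. So $C'$ also satisfies (5). Induction on $s$ gives $C|_{U_s}\cong C'|_{U_s}$ for all $s\ge 1$, and hence $C\cong C'$. The proposition follows from (2). ∎

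## 4. Constructing a model

Let $\mathfrak n=(a,b)\subset A$. Let $Z_m\subseteq H_m$ be the locus of ideals $I$ with $A/I$ supported at the origin, and put $Z_0=\{A\}$. For $m\ge1$, let $N_m\subseteq Z_m\times Z_{m-1}$ be the closed set of nested pairs of ideals.

**Lemma 4.** *For $m\ge1$ we have $\dim Z_m\le\dim N_m=m-1$.*

*Proof.* For $I\in Z_m$ put $r=\dim I/\mathfrak nI$. The Koszul complex $A/I\to(A/I)^{\oplus2}\to A/I$ of $a,b$ computes $\operatorname{Tor}^A(A/I,A/\mathfrak n)$. Its homology groups are the socle of $A/I$, the space $I/\mathfrak nI$, and $\mathbb C$. Its Euler characteristic is zero. So the socle, which is nonzero, has dimension $r-1$.

The fibre of $N_m\to Z_m$ over $I$ consists of the lines in the socle. It is nonempty, of dimension $r-2$. The fibre of $N_{m+1}\to Z_m$ over $I$ consists of the hyperplanes in $I/\mathfrak nI$, and has dimension $r-1$. Stratifying $Z_m$ by $r$, we obtain
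$$\dim Z_m\le\dim N_m,\qquad \dim N_{m+1}=\dim N_m+1.$$
Finally, $N_1$ is a point. ∎

**Proposition 5.** *Let $n\ge2$. Suppose that $X_{n-1}$ is an $(n-1)$-model and is Gorenstein with canonical sheaf $\mathcal O(-1)$. Then there is an $n$-model $g:Y\to X_n$ such that $g$ is surjective and $Y$ is Gorenstein with $\omega_Y\cong g^*\mathcal O(-1)$.*

*Proof.* Write $M'$ and $B'$ for the sheaves coming from $H_{n-1}$. Put $T=X_{n-1}\times V$, and call its last coordinate $p_n$. Lemma 1 gives a resolution $0\to B'\to K\to\mathcal I\to0$ of the universal ideal on $T$, with $K$ of rank $n$. Define
$$\pi:Y=\operatorname{Proj}\operatorname{Sym}\mathcal I\longrightarrow T .$$
Let $L$ be the tautological quotient line bundle of $\pi^*\mathcal I$. Let $f:Y\to V^n$ be the projection, which is proper.

*The map to $H_n$.* On $Y$ we have surjections $M'\to\pi^*\mathcal I\to L$. They are $A\otimes\mathcal O_Y$-linear, where $A$ acts on the last two terms by evaluation at $p_n$. The kernel $M$ of the composite is thus an ideal of $A\otimes\mathcal O_Y$. Writing $B$ for the quotient by this ideal, we have exact sequences
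$$0\to M\to M'\to L\to0,\qquad 0\to L\to B\to B'\to0.\tag{6}$$
So $B$ is locally free of rank $n$. It defines a morphism $Y\to H_n$, under which $M$ and $B$ are the pullbacks of the sheaves in (1).

The closed points of $Y$ are the triples $(I,I',p)$ with
$$(I',p_1,\dots,p_{n-1})\in X_{n-1},\qquad I\subset I',\qquad I'/I\cong\mathbb C_{p_n}.$$
For each such triple, $(I,p)$ is a point of $X_n$. Every point of $X_n$ arises in this way, because $A/I$ has nonzero socle at $p_n$.

*Fibre dimensions.* Suppose the distinct entries of $p$ have multiplicities $m_1,\dots,m_k$, where $m_1$ is the multiplicity of $p_n$. Decompose subschemes according to their support. Then $f^{-1}(p)$ and $N_{m_1}\times Z_{m_2}\times\dots\times Z_{m_k}$ both map injectively to $H_n\times H_{n-1}$, with the same image. Lemma 4 gives $\dim f^{-1}(p)\le n-k$, which is (M1).

Consequently, the preimage of the locus $|p|=k$ has dimension at most $n+k$. Over the locus $|p|=n$, the map $f$ is an isomorphism.

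*Local structure.* Consider the $\mathbb P^{n-1}$-bundle $\mathbb P(K)=\operatorname{Proj}\operatorname{Sym}K$ over $T$, whose tautological line bundle we also call $L$. It is a Gorenstein variety of dimension $3n-1$. Inside it, $Y$ is the zero scheme of $B'\to L$, so $Y$ is locally cut out by $n-1$ equations.

Every component of $Y$ therefore has dimension at least $2n$. By the fibre estimate, $Y$ is irreducible of dimension $2n$ and generically reduced. So the equations form a regular sequence. Hence $Y$ is Gorenstein and, being generically reduced, is reduced.

It follows that $Y\to H_n\times V^n$ factors through a proper surjection $g:Y\to X_n$. Using $\det K\cong\det B'$, adjunction and (6), we get
$$\omega_Y\cong\pi^*\omega_T\otimes(\det K\otimes L^{-n})\otimes\bigl((\det B')^{-1}\otimes L^{n-1}\bigr)\cong(\det B')^{-1}\otimes L^{-1}\cong(\det B)^{-1}.$$

*Cohomology.* The Koszul resolution of $\mathcal O_Y$ on $\mathbb P(K)$ has terms $\bigwedge^jB'\otimes L^{-j}$ for $0\le j\le n-1$. The line bundles $L^{-1},\dots,L^{-(n-1)}$ on $\mathbb P(K)$ have zero derived direct image on $T$. Pushing forward the resolution and its twist by $L$ gives
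$$R\pi_*\mathcal O_Y=\mathcal O_T,\qquad R\pi_*L=[B'\to K]\cong\mathcal I .$$
Hence
$$\begin{aligned}
H^i(Y,\mathcal O)&=H^i(X_{n-1},\mathcal O)\otimes A,\\
H^i(Y,M')&=H^i(X_{n-1},M')\otimes A,\\
H^i(Y,L)&=H^i(T,\mathcal I)=H^i(X_{n-1},M').
\end{aligned}$$
All three groups vanish for $i>0$, by (M2) for $X_{n-1}$. Under these identifications, the map $H^0(Y,M')\to H^0(Y,L)$ sends $u\otimes1$ to $u$, so it is surjective. The first sequence in (6) now gives $H^i(Y,M)=0$ for $i>0$. This proves (M2). ∎

## 5. Proof of Theorems A and B

We prove the following statement by induction on $n$:

> $X_n$ is an $n$-model, it is Gorenstein with canonical sheaf $\mathcal O(-1)$, and part 2 of Theorem A holds for all $l$.

For $n=1$ this is clear, since $X_1=V$, $B=\mathcal O$ and $Z(1,l)\cong V$. Let $n\ge2$, and assume the statement for all smaller values. Let $g:Y\to X_n$ be the model from Proposition 5.

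**Step 1: the theorem on $Y$.** We have
$$H^i(Y,M^{\otimes j})=0\qquad\text{for } i\ge\max(1,j).$$
For $j=0$ this is (M2), and for $j\ge n$ it follows from (3). For $1\le j<n$, the variety $X_j$ is a $j$-model by induction. Proposition 3 identifies the group with $H^i(X_j,M^{\otimes n})$, which vanishes for $i\ge j$ by (3) applied to $X_j$.

More generally, for all $j,l\ge0$,
$$H^i(Y,M^{\otimes j}\otimes B^{\otimes l})=0\qquad\text{for } i\ge\max(1,j).\tag{7}$$
This follows by induction on $l$ from the exact sequence
$$0\to M^{\otimes(j+1)}\otimes B^{\otimes l}\to A\otimes M^{\otimes j}\otimes B^{\otimes l}\to M^{\otimes j}\otimes B^{\otimes(l+1)}\to0 .$$
Indeed, for $i\ge\max(1,j)$, both $H^i$ of the middle term and $H^{i+1}$ of the left term vanish.

Taking $j=0$ in (7) gives $H^i(Y,B^{\otimes l})=0$ for $i>0$. Taking $i=j=1$ shows that
$$A\otimes H^0(Y,B^{\otimes l})\to H^0(Y,B^{\otimes(l+1)})$$
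is surjective. So every $\operatorname{ev}_l$ is surjective. With Lemma 2, we obtain
$$H^0(Y,B^{\otimes l})=R(n,l),\qquad H^i(Y,B^{\otimes l})=0\quad(i>0).\tag{8}$$

**Step 2: $Rg_*\mathcal O_Y=\mathcal O_{X_n}$.** The scheme $X_n$ is projective over the affine variety $V^n$. The line bundle $\mathcal O(1)$ is ample on it, because $\rho$ is finite. Choose $k$ so large that all the sheaves $(R^ig_*\mathcal O_Y)(k)$ are globally generated and have no higher cohomology. Then
$$H^0\bigl(X_n,(R^ig_*\mathcal O_Y)(k)\bigr)=H^i(Y,\mathcal O(k)).$$
The line bundle $\mathcal O(k)=(\bigwedge^nB)^{\otimes k}$ is a direct summand of $B^{\otimes nk}$. By (8), the displayed group is zero for $i>0$. Hence $R^ig_*\mathcal O_Y=0$ for $i>0$.

The surjection $\operatorname{ev}_{nk}$ factors through $H^0(X_n,B^{\otimes nk})$. So pullback of sections from $X_n$ to $Y$ is surjective for $B^{\otimes nk}$, and therefore for its summand $\mathcal O(k)$. Since $(g_*\mathcal O_Y)(k)$ is globally generated, the map $\mathcal O_{X_n}\to g_*\mathcal O_Y$ is surjective. It is injective because $X_n$ is reduced and $g$ is surjective.

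**Step 3: descent to $X_n$.** By Step 2 and the projection formula,
$$H^i(H_n,P\otimes B^{\otimes l})=H^i(X_n,B^{\otimes l})=H^i(Y,B^{\otimes l}).$$
These identifications are compatible with the maps from $\mathbb C[V^n\times V^l]$. So (8) proves part 2 of Theorem A for $n$.

Grothendieck duality computes the dualizing complex of $X_n$:
$$\omega^\bullet_{X_n}\cong R\mathcal Hom(Rg_*\mathcal O_Y,\omega^\bullet_{X_n})\cong Rg_*\omega_Y^\bullet\cong Rg_*g^*\mathcal O(-1)[2n]\cong\mathcal O(-1)[2n].$$
Thus $X_n$ is Gorenstein, with canonical sheaf $\mathcal O(-1)$.

The scheme $X_n$ is reduced and is the image of $Y$, so it is integral and satisfies (M1). It is birational to $V^n$ by (F1). It satisfies (M2) by Step 2 and the projection formula. So $X_n$ is an $n$-model, and the induction is complete.

Finally, $\rho$ is a finite surjection of degree $n!$ from a Cohen–Macaulay variety to a smooth one. It is therefore flat, and $P$ is locally free of rank $n!$. This finishes the proof of Theorem A. Theorem B is Proposition 3 for the models $X_n$ and $X_l$. ∎

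## 6. Two consequences

Write $p_i=(x_i,y_i)$ and $q_k=(a_k,b_k)$. The main technical input of the original proof now follows from the theorem.

**Corollary 6 (the polygraph theorem of [H1]).** *$R(n,l)$ is a free module over $\mathbb C[\mathbf y]=\mathbb C[y_1,\dots,y_n]$.*

*Proof.* For fixed $\mathbf y$, the locus of $p\in V^n$ with $|p|=k$ has dimension at most $k$. By (M1), the fibres of $X_n\to\operatorname{Spec}\mathbb C[\mathbf y]$ have dimension at most $n$. Since $X_n$ is Cohen–Macaulay of dimension $2n$, this morphism is flat.

By Theorem A, the Čech complex of $B^{\otimes l}$ for a finite affine cover of $X_n$ is then a finite right resolution of $R(n,l)$ by flat $\mathbb C[\mathbf y]$-modules. So $R(n,l)$ is flat. It is also nonnegatively graded, hence free. ∎

For completeness we include the second vanishing theorem of [H2] (Theorem 2.2 there). This deduction is Haiman's [H0, H2].

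Let $\mathfrak m$ be the homogeneous maximal ideal of $\mathbb C[V^n]^{S_n}$. Give $Z_n=\sigma^{-1}(0)$ the scheme structure defined by $\mathfrak m\mathcal O_{H_n}$. This structure is reduced by [H0], a fact the proof does not need.

**Corollary 7.** *We have $H^i(Z_n,P\otimes B^{\otimes l})=0$ for $i>0$, and restriction of sections induces an isomorphism*
$$R(n,l)/\mathfrak mR(n,l)\cong H^0(Z_n,P\otimes B^{\otimes l}).$$

*Proof.* Work on $H_n$. Put $\theta=\frac1n\operatorname{tr}:B\to\mathcal O$ and $B_0=\ker\theta$, so that $B=\mathcal O\oplus B_0$. Checking on the locus of distinct points gives
$$\theta(a^rb^s)=\tfrac1n\textstyle\sum_ix_i^ry_i^s .$$
By Weyl's theorem [W], these elements with $r+s>0$ generate $\mathfrak m$. The sections $e_{rs}=a^rb^s-\theta(a^rb^s)$ generate $B_0$.

Let $G=B_0\oplus\mathcal O\oplus\mathcal O$, which has rank $n+1$. Define
$$\xi:B\otimes G\to B,\qquad u\otimes(v,\lambda,\mu)\mapsto u\,(v+\lambda a+\mu b).$$
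Its image is the ideal $J$ generated by $a$, $b$ and the $e_{rs}$. Thus $J=(a,b)B+\mathfrak mB$. We have $J\supseteq\ker\theta$ and $\theta(J)=\mathfrak m\mathcal O$, so $\theta$ induces $B/J\cong\mathcal O_{Z_n}$.

The scheme $\operatorname{Spec}B$ is finite and flat over $H_n$, hence Cohen–Macaulay of pure dimension $2n$. By Lemma 4, $\dim Z_n\le n-1$. So the $n+1$ local generators of $J$ form a regular sequence along their zero locus, and the Koszul complex $B\otimes\bigwedge^\bullet G$ resolves $\mathcal O_{Z_n}$.

Tensor this resolution with $Q=P\otimes B^{\otimes l}$. Every term is a direct summand of a sum of bundles $P\otimes B^{\otimes j}$, so it has no higher cohomology. Hence $H^i(Z_n,Q)=0$ for $i>0$, and $H^0(Z_n,Q)$ is the cokernel of
$$H^0(Q\otimes B\otimes G)\longrightarrow H^0(Q\otimes B)=R(n,l+1).$$

Apply Theorem A with exponent $l+2$ and project the last tensor factor onto $B_0$. This shows that the $e_{rs}$ generate $H^0(Q\otimes B\otimes B_0)$ over $R(n,l+1)$. So the image of the displayed map is the ideal
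$$J'=(a_{l+1},b_{l+1})+\mathfrak mR(n,l+1).$$
By the definition of $\xi$, this image contains $H^0(Q\otimes B_0)$. That is the kernel of the $R(n,l)$-linear retraction $\theta:R(n,l+1)\to R(n,l)$. The trace formula gives $\theta(J')=\mathfrak mR(n,l)$. Therefore the inclusion $R(n,l)\subseteq R(n,l+1)$ induces
$$R(n,l)/\mathfrak mR(n,l)\cong R(n,l+1)/J'=H^0(Z_n,Q).\qquad∎$$

The character formulas of [H2, §3], including the dimension $(n+1)^{n-1}$ of the diagonal harmonics, are derived there from these two vanishing theorems. That derivation uses torus localization and the identification of the characters of the fibres of $P$ at torus-fixed points with Macdonald polynomials. We have nothing to add to it.
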